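\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\d{{\rm d}}
\def\ha{\tfrac12}
\def\pd{\partial}
\def\an#1{\langle #1\rangle}
\def\nm#1{\Vert #1\Vert}
\begin{document}
\title{On the existence of non-K\"ahler shrinking Ricci solitons in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(M,g)$ be a complete Riemannian 4-manifold. It is called a {\it shrinking gradient Ricci soliton} if $\Ric+\nabla^2f=\mu g$ for a function $f$ and a constant $\mu>0$. Such manifolds model finite-time singularities of Ricci flow. The known examples are Einstein, K\"ahler or products, up to finite covers, and only five of them are noncompact and simply-connected.

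We construct infinitely many more. For every large $k$ there is a simply-connected, non-K\"ahler shrinking gradient Ricci soliton with second Betti number $k+1$, asymptotic to a cone over $S^3/\Z_k$. It is obtained by inserting a small Riemannian Schwarzschild metric into the Gibbons--Hawking space whose centres form a regular $k$-gon. Each of these solitons models a singularity of Ricci flow on a closed 4-manifold.
\end{abstract}

\section{Introduction}
\label{s1}

Let $(M,g)$ be a complete Riemannian manifold. We use the following terms.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item $(M,g)$ is a {\it shrinker}, or shrinking gradient Ricci soliton, if $\Ric(g)+\nabla^2f=\mu g$ for some smooth function $f$ and constant $\mu>0$. It then generates a Ricci flow which contracts self-similarly.
\item $(M,g)$ is {\it asymptotically conical} if the metrics $s^{-2}g$ converge as $s\to\infty$, smoothly away from the vertex, to a cone over a closed Riemannian manifold.
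\end{itemize}
Shrinkers are classified in dimensions two and three. In dimension four the known noncompact, simply-connected examples are $\R^4$, $S^3\times\R$, $S^2\times\R^2$, the soliton of Feldman, Ilmanen and Knopf \cite{FIK} on the blow-up of $\C^2$, and the soliton of Bamler, Cifarelli, Conlon and Deruelle \cite{BCCD} on the blow-up of $\C\times\C{\rm P}^1$. There are no other noncompact K\"ahler examples \cite{BCCD,CDS,LiWa2}.

It has been an open problem whether this list is complete. More basically, it has been open whether any 4-dimensional shrinker, compact or not, fails to be Einstein, K\"ahler or a product after passing to a finite cover. See Cao \cite{Cao} for background. We answer both questions.
\medskip

\noindent{\bf Theorem A.} {\it For every sufficiently large integer $k$ there is a simply-connected $4$-dimensional shrinker $(M_k,g)$ with $b_2(M_k)=k+1$, asymptotic to a cone over a lens space $S^3/\Z_k$. It is not Einstein, not a product, and not K\"ahler for either orientation. The manifold $M_k$ is obtained from the minimal resolution of the $A_{k-1}$ singularity $\C^2/\Z_k$ by surgery on one circle.}
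\medskip

A theorem of Stolarski \cite{Stol}, recalled in \S\ref{s21}, then gives:
\medskip

\noindent{\bf Corollary B.} {\it Infinitely many pairwise non-homeomorphic, simply-connected, noncompact shrinkers occur as models of finite-time singularities of Ricci flow on closed $4$-manifolds.}
\medskip

Non-K\"ahler asymptotically conical shrinkers were found in dimensions five to nine by Angenent and Knopf \cite{AnKn}, using doubly warped products. In dimension four, Ozuch \cite{Ozuc}, Li and Sun \cite{LiSu}, Broder and Lafuente \cite{BrL} and Chu and Stern \cite{ChSt} have recently constructed positive Einstein metrics with arbitrarily large $b_2$. These are compact shrinkers with $f$ constant. We know of no earlier 4-dimensional example with the properties in Theorem A.

Our method is adapted from the construction of Hamiltonian stationary Lagrangians by Joyce, Lee and Schoen \cite{JLS}. They place a very small copy of a rigid model solution in an ambient manifold, solve the equation equivariantly up to a finite-dimensional error, and use the variational origin of the equation to identify that error. Our rigid model is the Riemannian Schwarzschild metric, which replaces a neighbourhood of a short closed geodesic as in Anderson \cite{Ande}. Two features differ from \cite{JLS}. The size of the model is dictated by the length of the geodesic, so the ambient space must itself degenerate. Also, symmetry fixes the position of the model, and the remaining parameter lies in an interval rather than a closed manifold, so we must compute the leading term of the error.

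The ambient space is a Ricci-flat ALE manifold of Gibbons and Hawking \cite{GiHa}, viewed as a resolution of the flat orbifold shrinker $\R^4/\Z_k$. Resolutions of this kind are usually obstructed; see Biquard \cite{Biqu} for Einstein metrics, and Li and Wang \cite{LiWa1} and Deruelle and Ozuch \cite{DeOz} for solitons. The point of this paper is that the Schwarzschild piece contributes to the obstruction with the opposite sign to $\mu$. In our normalization the two contributions cancel when $\mu\approx1/k$. The idea that a gluing obstruction drives a slow Ricci flow appears in Brendle and Kapouleas \cite{BrKa} and in \cite{DeOz}.

Section \ref{s2} collects background and proves the rigidity we need for the Schwarzschild metric. Section \ref{s3} gives linear estimates, uniform up to powers of $\log k$, on the Gibbons--Hawking spaces and on the conical end. The equation is set up in \S\ref{s4} and solved in \S\ref{s5} up to a multiple of one tensor. In \S\ref{s6} we show that this multiple vanishes for some $\mu$. We end with some questions in \S\ref{s7}.

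\section{Background material}
\label{s2}

\subsection{Shrinking Ricci solitons}
\label{s21}

We use the following known results.

\begin{thm}\label{known}
{\rm(a)} {\rm(Naber \cite{Nabe}.)} Suppose $(M,g)$ is complete with bounded curvature, and $\Ric(g)+\ha L_Yg=\mu g$ for a complete vector field $Y$ and $\mu>0$. Then $(M,g)$ is a shrinker.

{\rm(b)} {\rm(Munteanu and Wang \cite{MuWa}.)} A noncompact shrinker whose Ricci curvature tends to zero at infinity is asymptotically conical.

{\rm(c)} {\rm(Conlon, Deruelle and Sun \cite{CDS}.)} A noncompact shrinking gradient K\"ahler--Ricci soliton of complex dimension two whose scalar curvature tends to zero at infinity is $\C^2$ or the soliton of \cite{FIK}.

{\rm(d)} {\rm(Stolarski \cite{Stol}.)} Every asymptotically conical shrinker models a finite-time singularity of Ricci flow on a closed manifold.
\end{thm}

Write $B_gh=\dv_gh-\ha\d\tr_gh$ for the Bianchi operator on symmetric 2-tensors. Write $\Delta_L$ for the Lichnerowicz Laplacian, with leading term $\nabla^*\nabla$. On functions we take $\Delta=\dv\nabla$. We identify vector fields and 1-forms using the metric. Then
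\begin{equation}
B_g\Ric(g)=0,\qquad \Ric'_g(h)=\ha\Delta_Lh+\ha L_{B_gh}\,g,
\label{linric}
\end{equation}
where $\Ric'_g$ is the linearization at $g$. If $g$ is Ricci-flat, then also
\begin{equation}
B_g(L_\xi g)=-\nabla^*\nabla\xi,\qquad B_g\Delta_Lh=\nabla^*\nabla B_gh.
\label{commute}
\end{equation}

\subsection{Gibbons--Hawking spaces}
\label{s22}

Let $y_1,\ldots,y_k\in\R^3$ be distinct points, called the {\it centres}. Put
\[
\ell=1/k,\qquad V_i=\frac{\ell}{2|y-y_i|},\qquad V=V_1+\cdots+V_k.
\]
Over the complement of the centres there is a circle bundle, with fibre $\R/2\pi\ell\Z$, carrying a connection $\theta$ with $\d\theta=*\d V$. Adding one point over each centre gives a manifold $N_k$ with a complete hyperk\"ahler metric \cite{GiHa}
\[
g_k=V\,\d y^2+V^{-1}\theta^2.
\]
It is diffeomorphic to the minimal resolution of the $A_{k-1}$ singularity, so it is simply-connected with $b_2=k-1$. The functions $|y-y_i|$ are smooth on $N_k$.

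We write $\pd$ for Euclidean derivatives. {\it All integrals over $N_k$ use the Riemannian measure divided by $2\pi\ell$.} Thus for $S^1$-invariant functions,
\[
\int_{N_k}\phi=\int_{\R^3}\phi V\,\d y,\qquad |\d\phi|^2=V^{-1}|\pd\phi|^2,\qquad \Delta_{g_k}\phi=V^{-1}\Delta_y\phi .
\]

The parallel self-dual forms are $\omega_j=\theta\wedge\d y^j-V*\d y^j$, where $y^1,y^2,y^3$ are the coordinates on $\R^3$. Regarding 2-forms as endomorphisms, each trace-free symmetric tensor is uniquely $\sum_j\omega_j\circ\eta_j$ with $\eta_1,\eta_2,\eta_3$ anti-self-dual. Under this identification $\Delta_L$ acts by the Hodge Laplacian on each $\eta_j$.

An $S^1$-invariant anti-self-dual form is $\eta=\theta\wedge a+V*a$ for a 1-form $a$ on the complement of the centres, and $|\eta|^2$ is twice the Euclidean $|a|^2$. We have $\d\eta=-\theta\wedge\d a+V^{-1}\dv(V^2a)*1$, so
\begin{equation}
\int_{N_k}|\d\eta|^2=\int_{\R^3}\bigl(|\curl a|^2+V^{-4}|\dv(V^2a)|^2\bigr)\d y .
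\label{energy}
\end{equation}
Since $V$ is harmonic, away from the centres we also have
\begin{equation}
\dv(V^2\pd\phi)=V\Delta_y(V\phi).
\label{conj}
\end{equation}

\subsection{Rigidity of the Riemannian Schwarzschild metric}
\label{s23}

Let $m>0$, $x\in\R^3$, $r=|x|\ge m/2$ and $t\in\R/8\pi m\Z$. The metric
\[
g_S=\Bigl(\frac{1-m/2r}{1+m/2r}\Bigr)^2\d t^2+\Bigl(1+\frac m{2r}\Bigr)^4\d x^2
\]
is smooth and Ricci-flat on $\R^2\times S^2$. The $t$-circles collapse along the 2-sphere $r=m/2$, called the {\it bolt}. With $g_0=\d t^2+\d x^2$ we have
\begin{equation}
g_S=g_0+\frac{2m}r\,S+O(m^2r^{-2}),\qquad S=\d x^2-\d t^2 .
\label{tail}
\end{equation}
Put $s=r+m^2/4r$. The functions $\hat x_j=sx_j/r$ are harmonic, so the tensors $\nabla^2\hat x_j$ lie in the kernel of $\Delta_L$. They correspond to translations.

Outside a compact set, $\Delta_L$ on $S^1$-invariant tensors is a system on $\R^3$ asymptotic to the Laplacian. So the weighted theory of \cite{Bart,LoMc} applies. For $0<\sigma<1$, the operator $\Delta_L$ is Fredholm from $C^{2,\alpha}$ tensors of order $r^{-\sigma}$ to $C^{0,\alpha}$ tensors of order $r^{-\sigma-2}$. Its kernel $\cal K$ does not depend on $\sigma$, and its image is the annihilator of $\cal K$.

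The next result plays the part of Hamiltonian rigidity in \cite{JLS}. The separation of variables goes back to Regge and Wheeler \cite{ReWh}.

\begin{prop}\label{rigid}
$\cal K$ is spanned by $\nabla^2\hat x_1,\nabla^2\hat x_2,\nabla^2\hat x_3$.
\end{prop}

\begin{proof}
Let $h\in\cal K$. By \eqref{commute} the decaying 1-form $Bh$ is harmonic. Hence $Bh=0$ and $\Ric'(h)=0$. We first show that, off the bolt, $h$ is {\it pure gauge}, that is, $h=L_\xi g_S$ with $\xi$ an $S^1$-invariant vector field. We may treat the parts of $h$ which are odd and even under $t\mapsto-t$ separately. Write
\[
g_S=e^{2u}\d t^2+e^{-2u}\gamma,\quad \gamma=\d s^2+b^2g_{S^2},\quad b^2=s^2-m^2,\quad e^{2u}=\frac{s-m}{s+m},
\]
so that $u'=m/b^2$.

If $h$ is odd, then $h=2e^{2u}\d t\cdot A$ for a spatial 1-form $A$. The linearized equation is $\d^*(e^{3u}\d A)=0$ in the metric $e^{-2u}\gamma$. Pair this with $A$ and integrate. The boundary term vanishes at the bolt since $e^u=0$ there, and at infinity since we may take $\sigma>\ha$. So $A=\d\phi$, and we take $\xi=\phi\,\pd_t$.

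If $h$ is even, it is a solution $(\dot\gamma,\dot u)$ of the linearization of the static equations $\Ric(\gamma)=2\d u\otimes\d u$ and $\Delta_\gamma u=0$. We separate variables using a spherical harmonic $\Theta$ of degree $n$, and put $\lambda=n(n+1)$.

For $n=0$, use the area radius as a coordinate. The linearized form of Birkhoff's theorem shows that, up to gauge, $h$ is a variation of the mass and of the scale of $t$. The scale does not vary, since $h$ decays. The surface gravity does not vary, since $h$ is smooth at the bolt and the period of $t$ is fixed. Hence the mass does not vary.

For modes built from $*\d\Theta$ we have $\dot u=0$. By an integration in $s$ we gauge away the mixed component, leaving $\dot\gamma=c(s)b^2L_{*\d\Theta}\,g_{S^2}$. This is zero if $n=1$. If $n\ge2$ the Codazzi equation gives $c'=0$, so the mode is pure gauge.

The remaining modes can be gauged to the form
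\[
\dot\gamma=\Theta\bigl(e(s)\d s^2+c(s)b^2g_{S^2}\bigr),\qquad \dot u=v(s)\Theta .
\]
If $n\ge2$, the trace-free angular equation gives $e=0$. If $n=1$, we arrange $e=0$ by a further change of gauge. The Codazzi, Laplace and Gauss equations become
\begin{equation}
c'=-4u'v,\quad (b^2v')'=\Bigl(\lambda+\frac{4m^2}{b^2}\Bigr)v,\quad \frac{b'}bc'-\frac{\lambda-2}{2b^2}\,c=2u'v' .
\label{odes}
\end{equation}
For $n=1$ the first and third equations make $v$ a multiple of $b^{-2}$. So the solutions form a space of dimension at most two. They all come from the vector fields $\xi_1\Theta\pd_s+\xi_2(s)\nabla_{S^2}\Theta$ with $\xi_1$ constant and $b^2\xi_2'=-\xi_1$.

For $n\ge2$ the change of gauge is explicit. Suppose $h$ contains the terms $2h_1\d s\cdot\d\Theta$ and $h_2(s+m)^2\nabla_{S^2}^2\Theta$. Then $h_1,h_2$ are smooth functions of $s\ge m$, and removing these terms changes $v$ by $m\bigl(\ha h_2'-h_1/(s+m)^2\bigr)$. So $v$ is bounded and tends to zero at infinity. By the second equation of \eqref{odes}, $v^2$ is a convex function of $u\in(-\infty,0)$. It is bounded and tends to zero as $u\to0$, so it vanishes. Then $c=0$ by \eqref{odes}.

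Thus $h=L_\xi g_S$ off the bolt, and $\xi$ is harmonic there by \eqref{commute}. Integrating the identity $\nabla^2\xi=\Rm*\xi+\nabla h*1$ along radial geodesics shows that $\xi$ is bounded near the bolt and is $O(r)$ at infinity. The bolt has codimension two, so $\xi$ extends smoothly across it.

By the weighted theory, $\xi$ is asymptotic to a field linear in $x$. This field is a rotation, because $L_\xi g_S\to0$. Subtracting the rotation leaves a field asymptotic to a constant. Subtracting a combination of $\pd_t$ and the $\nabla\hat x_j$ then leaves a decaying harmonic field, which is zero.
\end{proof}

Let $D_k\subset{\rm SO}(3)$ be the group of the $2k$ rotations preserving a regular $k$-gon centred at $0$, where $k\ge3$. It fixes no nonzero vector.

\begin{cor}\label{schw}
For $0<\sigma<1$, the operator $\Delta_L$ is an isomorphism between the $S^1\times D_k$-invariant parts of the weighted spaces above. In scale-invariant norms, its inverse is bounded independently of $k$ and $m$.
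\end{cor}

\begin{proof}
By scaling take $m=1$. Consider the $S^1$-invariant tensors having no component in the 3-dimensional irreducible representation of ${\rm SO}(3)$. On these, $\Delta_L$ is an isomorphism by Proposition \ref{rigid}. They include the $S^1\times D_k$-invariant tensors for all $k\ge3$.
\end{proof}

\section{The ambient space, with estimates}
\label{s3}

From now on $k$ is large. We write $a\lesssim b$ if $a\le C(\log k)^Cb$ for a constant $C$ independent of $k$. The notation $O(\cdot)$ involves no logarithms, and for smooth tensors it includes the corresponding scale-invariant bounds on derivatives. Fix $\alpha\in(0,1)$, and a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{Centres on a regular polygon}
\label{s31}

Let $y_1,\ldots,y_k$ be the vertices of a regular $k$-gon on a unit circle about $0$. Each element of $D_k$ lifts to isometries of $N_k$ preserving $\theta$, and just one lift fixes the fibre over $0$ pointwise. So $G=S^1\times D_k$ acts on $N_k$. The word {\it invariant} will mean $G$-invariant.

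\begin{dfn}\label{weights}
Let $d(y)$ be the distance from $y$ to the unit circle, and $\delta(y)$ the distance to $\{0,y_1,\ldots,y_k\}$. Put $r=|y|/\sqrt2$ and $R=\sqrt{2|y|}$. Define a length scale $\rho$ and a weight $w$ by
\[
(\rho,w)=\begin{cases}
(r,\;r^{-1/2}) & \text{on the {\it inner region} } |y|<\ha,\\
(\ell+d,\;1) & \text{on the {\it middle region} } \ha\le|y|\le2,\\
\bigl(R,\;\min(R,\sqrt k)^{-1}\bigr) & \text{on the {\it outer region} } |y|>2.
\end{cases}
\]
For a tensor $T$, let $[T]_j(p)$ be its $C^{j,\alpha}$ norm on a ball of small fixed radius about $p$, with derivatives and distances measured in units of $\rho(p)$. H\"older quotients are formed by parallel transport along geodesics. Finally set
\begin{gather*}
P=\ell\sum_i|y-y_i|,\qquad X=\nabla P,\qquad o=\nabla^2P-g_k=\ha L_Xg_k-g_k,\\
\tau=\ell^{-1}\sum_i\chi\bigl(|y-y_i|/\ell\bigr)\,o .
\end{gather*}
\end{dfn}

We have $\Delta_{g_k}P=4$. Hence $X$ is harmonic, and
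\[
\tr o=0,\qquad \dv o=0,\qquad \Delta_Lo=0 .
\]
The tensor $o$ represents a change in the size of the polygon. Its analogue on a general Ricci-flat ALE space is used by Biquard and Hein \cite{BiHe}.

\begin{lem}\label{geom}
{\rm(i)} On the middle region, $C^{-1}(1+\ell/\delta)\le V\lesssim1+\ell/\delta$. For each $j\ge0$ we have there
\[
|\nabla^j\Rm|\lesssim\rho^{-2-j},\quad |\nabla^jX|\lesssim\rho^{-j},\quad |\nabla^jo|\lesssim\rho^{-1-j},\quad |\nabla^j\tau|\lesssim\rho^{-2-j}.
\]
Also $|\pd P-\kappa y|\lesssim\rho$ there, for a constant $\kappa$ tending to $2/\pi$ as $k\to\infty$.

{\rm(ii)} Put $m=\ell/(2\sqrt2)$. The inner region has equivariant coordinates $x=y/\sqrt2$ and $t\in\R/8\pi m\Z$ in which $g_k=g_0+O(r^2)$ and $X=O(r)$. All derivatives of $g_k$ and $o$ in these coordinates are uniformly bounded, and $o(\pd_t,\pd_t)=-1$ at $r=0$.

{\rm(iii)} The outer region is identified with $\{z\in\R^4:|z|>2\}/\Z_k$, with $R=|z|$ and $G$ acting through ${\rm U}(2)/\Z_k$. If $g_E$ is the Euclidean metric, then $g_k=g_E+O(R^{-4})$, $X=z\cdot\pd+O(R^{-3})$ and $o=O(R^{-4})$.

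{\rm(iv)} $\int_{N_k}|o|^2=4\pi$ and $\int_{N_k}\an{\tau,o}\gtrsim\ell^{-1}$.
\end{lem}

\begin{proof}
(i) The bounds on $V$ follow by summing a harmonic series. Near $y_i$, write $y=y_i+\ell y'/\log k$. On $|y'|\le2$, the metric $g_k$ is $\ell^2/\log k$ times the Gibbons--Hawking metric with potential $1/(2|y'|)+v$, where $v$ is a positive, uniformly bounded harmonic function. Such metrics satisfy uniform interior bounds. Where $\delta\ge\ell/\log k$, we have $\delta\gtrsim\rho$ and $|\pd^jV|\le C_jV\delta^{-j}$. These two observations give the curvature bounds.

It follows that Schauder estimates hold in the norms $[\,\cdot\,]_j$ with constants $\lesssim1$. To see this, pull back by the exponential map on balls of radius $\rho/(\log k)^C$. Since $X$ is harmonic and $|X|=V^{-1/2}|\pd P|\le C$, we obtain the bounds on $X$, $o$ and $\tau$.

The function $P-\ell|y-y_i|$ has gradient $\kappa y_i$ at $y_i$, with $\kappa=\ell\sum_{j=1}^{k-1}\sin(\pi j/k)$. Its Hessian is $\lesssim1$ at points whose nearest centre is $y_i$. This gives the last assertion.

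(ii) On $|y|\le\ha$ the functions $V$ and $P$ are uniformly smooth. Also $V(0)=\ha$, and $\pd V(0)=\pd P(0)=0$. In radial gauge $\theta=\d t/\sqrt2+O(r^2)$, where $t$ has period $2\sqrt2\pi\ell=8\pi m$. For a unit vector $e$ tangent to a circle fibre,
\begin{equation}
o(e,e)=X(\log V^{-1/2})-1=-\frac{\pd P\cdot\pd V}{2V^2}-1 ,
\label{ott}
\end{equation}
which equals $-1$ over $y=0$.

(iii) Here $V=1/(2|y|)+O(|y|^{-3})$ and $P=|y|+O(|y|^{-1})$. The potential $1/(2|y|)$ defines the flat metric on $\R^4/\Z_k$. Integrating radially from infinity gives an invariant 1-form of size $O(|y|^{-3})$ by which the two connections differ. The estimates follow.

(iv) Bochner's formula gives $|o|^2=\Delta_{g_k}(\ha|X|^2-P)$. Put $q=\ell\sum_i(y\cdot y_i)^2/|y|^2$. Up to terms of lower order at infinity,
\[
P=|y|+\frac{1-q}{2|y|},\qquad V=\frac1{2|y|}\Bigl(1+\frac{3q-1}{2|y|^2}\Bigr).
\]
So $\ha|X|^2-P=-|y|^{-1}+O(|y|^{-2})$, and the divergence theorem in $\R^3$ gives $4\pi$.

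Now fix a small $\epsilon>0$. Consider points $y=y_i+\ell y'$ with $\epsilon\le|y'|\le2\epsilon$, where $y'$ makes an angle of at most $\pi/4$ with $y_i$. At these points $\pd V=-y'/(2\ell|y'|^3)+O(\ell^{-1})$, with a constant independent of $\epsilon$, and $\pd P$ is close to $\kappa y_i$. So $|o|\gtrsim\ell^{-1}$ by \eqref{ott}. These points fill a set of measure $\gtrsim k\ell^3=\ell^2$, which proves the last inequality.
\end{proof}

\subsection{Uniform estimates for the Lichnerowicz Laplacian}
\label{s32}

Consider the measure $V\rho^{-2}\d y$ on the middle region. By Lemma \ref{geom}(i), a Euclidean ball of radius $s\le4$ has mass $\lesssim s$ if $s\ge\ell$, and $\lesssim s^2/\ell$ if $s\le\ell$. So the Newtonian potential $U$ of this measure satisfies
\begin{equation}
0<U\lesssim1,\qquad \Delta_{g_k}U=-\rho^{-2}\ \text{ on the middle region}.
\label{newton}
\end{equation}
Over the middle region we also have $\int\rho^{-2}\lesssim1$, and hence $\int\rho^{-3}\lesssim\ell^{-1}$.

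For compactly supported $\phi$ on $\R^3$ we have $\int(-\Delta_yU/U)\phi^2\le\int|\pd\phi|^2$. Combine this with the usual Hardy inequality about $0$, and its local form on the balls $|y-y_i|<\ell$. We get
\begin{equation}
\nm{\phi/\delta}_{L^2(\R^3)}\lesssim\nm{\pd\phi}_{L^2(\R^3)}\qquad\text{for all }\phi\in\dot H^1(\R^3).
\label{hardy}
\end{equation}

\begin{lem}\label{coercive}
For every smooth, compactly supported, invariant symmetric $2$-tensor $h$ on $N_k$ there is $c\in\R$ with
\[
\int_{N_k}\rho^{-2}|h-c\,o|^2\lesssim\int_{N_k}\an{\Delta_Lh,h}.
\]
\end{lem}

\begin{proof}
In this proof $\nm{\cdot}$ is the Euclidean $L^2$ norm. Put $\varpi=V^{1/2}/\rho$. We have $\varpi\lesssim1/\delta$ and $|\pd V|\le V/\delta$ everywhere. So \eqref{hardy} deals with the trace of $h$, and we may assume $\tr h=0$.

By \S\ref{s22}, $h$ corresponds to a bounded, compactly supported, $\R^3$-valued 1-form $a$, which is $D_k$-equivariant. The right hand side is a fixed multiple of \eqref{energy}, and we normalize \eqref{energy} to be $1$.

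A $D_k$-equivariant map from the centres to $\R^3$ is a multiple of $y_i\mapsto y_i$, since $D_k$ contains the half-turn about $y_i$. Let
\[
T=\sum_iV_i\,y_i=Vy-\ha\pd P .
\]
Then $o$ corresponds to a nonzero multiple of $\pd(T/V)$. Indeed, its three 2-forms are harmonic and $O(R^{-4})$, hence closed. So its 1-form is $\pd\phi$ for a bounded equivariant $\phi$. By \eqref{conj}, $V\phi$ is a combination of the $V_i$, and so is a multiple of $T$. It therefore suffices to find $c$ with $\nm{\varpi(a-c\,\pd(T/V))}\lesssim1$.

Write $a=A+\pd\phi$, where $\dv A=0$ and $\phi$ is continuous and tends to zero at infinity. Then $\nm{\pd A}=\nm{\curl a}\le1$, so $\nm{\varpi A}\lesssim\nm{A/\delta}\lesssim1$. By \eqref{conj}, away from the centres,
\[
\Delta_y(V\phi)=F:=V^{-1}\dv(V^2a)-2A\cdot\pd V,\qquad \nm{F/V}\lesssim1 .
\]
Write $F=F_1+F_2$, where $F_1$ is the restriction of $F$ to the balls $|y-y_i|<\ell$. By the bounds on $V$,
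\[
\nm{\delta F_1}\lesssim\ell,\qquad \nm{(1+|y|)F_2}\lesssim1 .
\]
By \eqref{hardy} there are equivariant solutions $\psi_1,\psi_2\in\dot H^1$ of $\Delta_y\psi_j=F_j$, with
\[
\nm{\pd\psi_1}+\nm{\psi_1/\delta}\lesssim\ell,\qquad \nm{\pd\psi_2}+\nm{\pd^2\psi_2}+\sup|\psi_2|\lesssim1 .
\]
Outside the inner region $\varpi/V\lesssim\ell^{-1}$, and on a neighbourhood of the inner region $\psi_1$ is harmonic. Hence $\nm{\varpi\,\pd(\psi_1/V)}\lesssim1$.

By equivariance $\psi_2(y_i)=c_1y_i$ with $|c_1|\lesssim1$. So $\vartheta=\psi_2-c_1y$ vanishes at the centres. We claim that, on the middle region,
\begin{equation}
\nm{\pd\vartheta/\rho}+\nm{\vartheta/(\rho\delta)}\lesssim1 .
\label{rellich}
\end{equation}
The first term is bounded by applying \eqref{hardy} to $\pd\psi_2$. For the second, the balls $|y-y_i|<10\ell$ cover the tube $d\le2\ell$ with bounded overlap. Since $\vartheta(y_i)=0$, the Sobolev and Poincar\'e inequalities on each ball give
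\[
\bigl\Vert\vartheta/|y-y_i|\bigr\Vert\le C\bigl(\nm{\pd\vartheta}+\ell\nm{\pd^2\vartheta}\bigr).
\]
This bounds the second term on the tube. To extend the bound to $d\le\ha$, use the following Hardy inequality along the rays normal to the circle:
\[
\int_\ell^{1/2}|\vartheta|^2s^{-3}\d s\le C\int_\ell^{1/2}|\pd_s\vartheta|^2s^{-1}\d s+C\ell^{-3}\int_\ell^{2\ell}|\vartheta|^2\d s .
\]
Where $d\ge\ha$ the bound is immediate. This proves \eqref{rellich}. Using \eqref{hardy} again near $0$, we find that $\varpi\,\pd(\vartheta/V)$ has norm $\lesssim1$ on $|y|\le2$.

Set $\psi_3=\psi_2+2c_1T/\kappa$. Then
\[
\frac{\psi_3}V=\frac\vartheta V+\frac{2c_1}\kappa\,y+\frac{c_1}\kappa\cdot\frac{\kappa y-\pd P}V .
\]
The last two terms have gradient $\lesssim1$ on $|y|\le2$. This follows from Lemma \ref{geom}(i), since $|\pd^2P|\le CV$, and $|\pd V|/V^2\le C/\rho$ on the middle region. On $|y|\ge2$ we have $\pd(T/V)=O(|y|^{-2})$ and $\varpi|\pd(\psi_2/V)|\le C(|\pd\psi_2|+|\psi_2|/|y|)$. Thus $\nm{\varpi\,\pd(\psi_3/V)}\lesssim1$.

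Finally, $V\phi-\psi_1-\psi_3$ is harmonic away from the centres. It is locally in $L^2$, and is in $L^6$ near infinity. So it is a combination of the $V_i$, and by equivariance it equals $cT$ for some $c$. Then
\[
a-c\,\pd(T/V)=A+\pd(\psi_1/V)+\pd(\psi_3/V),
\]
and we have estimated all three terms.
\end{proof}

\begin{prop}\label{ghinv}
Let $f$ be an invariant symmetric $2$-tensor on $N_k$ with $[f]_0\le w\rho^{-2}$. Suppose $f$ vanishes where $r\le k^{-1/2}$ and where $R\ge2k^{1/4}$. Then there are an invariant $h$ and $\beta\in\R$, depending linearly on $f$, with
\[
\ha\Delta_Lh-\beta\tau=f,\qquad |\beta|\lesssim1,\qquad [h]_2\lesssim w .
\]
Moreover $[h]_2\lesssim k^{1/4}$ where $r\le k^{-1/2}$, and $[h]_2\lesssim k^{1/8}R^{-3/2}$ where $R\ge k^{1/4}$.
\end{prop}

\begin{proof}
Choose $\beta$ so that $f'=f+\beta\tau$ is $L^2$-orthogonal to $o$. Since $|\int\an{f,o}|\lesssim\ell^{-1}$, Lemma \ref{geom}(iv) gives $|\beta|\lesssim1$. The integral of $w^2\rho^{-2}$ over the support of $f'$ is $\lesssim1$, so $\int\rho^2|f'|^2\lesssim1$.

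By Lemma \ref{coercive}, pairing with $f'$ is a functional of norm $\lesssim1$ for the inner product $\int\an{\Delta_L\cdot,\cdot}$ on invariant test tensors. The Riesz representation theorem and Lemma \ref{coercive} give an invariant solution of $\ha\Delta_Lh=f'$ with $\int\rho^{-2}|h|^2\lesssim1$. We fix the free multiple of $o$ by requiring $\int\rho^{-2}\an{h,o}=0$.

Let $\cal B$ be a geodesic ball of radius $\rho/(\log k)^C$. Since $g_k$ is Ricci-flat, the mean value inequality holds on $\cal B$ with a uniform constant. Apply it to $\Delta|h|\ge-C|\Rm||h|-2|f'|$. This bounds $|h|^2$ at the centre by a multiple of its average over $\cal B$, plus a term $\lesssim w^2$. By invariance and volume doubling, this average is at most a constant times the average over $G\cdot\cal B$.

The set $G\cdot\cal B$ has measure $\gtrsim\rho^3$, $\rho^2$ and $\rho^4$ in the inner, middle and outer regions respectively. In the middle region this uses the $k$ rotations about the axis. Hence $|h|\lesssim r^{-1/2}$, $1$ and $R^{-1}$ in the three regions. Schauder estimates give $[h]_2\lesssim w$.

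On $r\le k^{-1/2}$ the tensor $h$ solves a homogeneous, uniformly elliptic system on a ball in $\R^3$, so interior estimates give the bound $k^{1/4}$. On $R\ge2k^{1/4}$ we have $\Delta|h|\ge-CR^{-6}|h|$, and $R^{-3/2}$ and $R^{-1/2}$ are positive strict supersolutions. Compare $|h|$ with a multiple of $R^{-3/2}$ plus $\epsilon R^{-1/2}$, and let $\epsilon\to0$. This gives the last estimate.
\end{proof}

\subsection{The drift Laplacian on the end}
\label{s33}

Let $\chi_1\ge0$ be a nonzero smooth function supported in $(1,2)$. On $\R^4$ put
\[
Z=k^{-3/2}\chi_1\bigl(R/\sqrt k\bigr)\,z\cdot\pd,\qquad w_\sigma=\min(R,\sqrt k)^{-\sigma}.
\]
We regard invariant tensors on $\R^4/\Z_k$ as tensors on $\R^4$.

\begin{prop}\label{gauss}
Let $\mu\in[\ha\ell,2\ell]$ and $\sigma\in\{\ha,1\}$. Let $f$ be an invariant symmetric $2$-tensor on $\R^4\setminus\{0\}$ with $[f]_0\le w_\sigma R^{-2}$. There is a unique pair $(h,\nu)$, with $\nu\in\R$ and with $h=O(w_\sigma)$ having mean zero on $\{R=\sqrt k\}$, such that
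\begin{equation}
-\Delta h+\mu\,z\cdot\pd h+\nu L_Zg_E=2f .
\label{ou}
\end{equation}
It satisfies $[h]_2\le Cw_\sigma$, and $|\nu|\le C$ if $\sigma=1$. The solution operator is norm-continuous in $\mu$.
\end{prop}

\begin{proof}
Rescaling by $\sqrt k$ reduces us to $\mu\in[\ha,2]$, with $\sqrt k$ replaced by $1$. The operator ${\cal A}=-\Delta+\mu z\cdot\pd$ acts on each component. It is self-adjoint for the measure $e^{-\mu R^2/2}\d z$, its kernel is the constants, and it has spectral gap $\mu$.

Constant symmetric tensors fixed by the circle are Hermitian forms. As a representation of $D_k$ these form $\R\oplus\R^3$. So the Gaussian mean of $f$ is a multiple of $g_E$. The Gaussian mean of $L_Zg_E$ is a positive multiple of $g_E$, by integration by parts. We choose $\nu$ so that $f'=2f-\nu L_Zg_E$ has mean zero.

Let $h_0$ be $\chi(R)$ times the Newtonian potential of $\chi(R)f'$, so that $[h_0]_2\le CR^{-\sigma}$. Then $f'-{\cal A}h_0$ has mean zero. It is bounded by $CR^{-\sigma}$ near $0$ and by $CR^{-2}$ near infinity. So it equals ${\cal A}h_1$ for some $h_1$ in the Gaussian Sobolev space. Local $W^{2,3}$ estimates bound $h_1$ on $R\le2$. Since ${\cal A}(1-R^{-2})=2\mu R^{-2}$, the weak maximum principle bounds it on $R\ge2$. Take $h=h_0+h_1$, adjusted by a constant.

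On $R\le2$ the derivative estimates are the usual ones. For large $R$, set $H(z,t)=h(z/\sqrt{-2\mu t})$ for $t<0$. Then
\[
(\pd_t-\Delta)H=(-2\mu t)^{-1}f'\bigl(z/\sqrt{-2\mu t}\bigr).
\]
On $\ha\le|z|\le4$ and $-4\le t<0$, the function $H$ is bounded, and the right hand side is bounded in $C^{0,\alpha}$ in $z$, uniformly in $t$. The interior Schauder estimate in the space variables \cite{Bran} then bounds $H(\cdot,t)$ in $C^{2,\alpha}$ on $1\le|z|\le2$, uniformly for $-2\le t<0$. This is the required bound on $[h]_2$.

If $f=0$, then the singularity of $h$ at $0$ is removable. Integrating against the Gaussian gives $\nu=0$, and then $h=0$. This proves uniqueness. Finally, \eqref{ou} shows that $[z\cdot\pd h]_0\le Cw_\sigma R^{-2}$. The difference of the solutions for $\mu$ and $\mu'$ solves \eqref{ou} with source $\pm(\mu-\mu')z\cdot\pd h$, which gives continuity.
\end{proof}

\section{Setting up the problem}
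\label{s4}

Take $m=\ell/(2\sqrt2)$, as in Lemma \ref{geom}(ii). Remove $\{r<m/2\}$ from $N_k$, and collapse the circles over $r=m/2$ as in \S\ref{s23}. This replaces $B^3\times S^1$ by $S^2\times B^2$. Call the resulting $G$-manifold $M_k$. Surgery on a circle in a simply-connected 4-manifold is connected sum with an $S^2$-bundle over $S^2$. So $M_k$ is simply-connected and $b_2(M_k)=k+1$.

Define an invariant metric $\bar g$ and vector field $\bar X$ on $M_k$. Outside the inner region they are $g_k$ and $X$. On the inner region put
\begin{align*}
\bar g&=g_0+\bigl(1-\chi(r/m)\bigr)(g_k-g_0)+\chi(10r)(g_S-g_0),\\
\bar X&=\bigl(1-\chi(r/m)\bigr)X .
\end{align*}
Then $\bar g=g_S$ near the bolt, and
\begin{equation}
\bar g-g_S=O(r^2)\ \text{ for } r\le\tfrac1{10},\qquad \bar g-g_k=O(m/r)\ \text{ for } 2m\le r\le\tfrac15 .
\label{close}
\end{equation}
We regard $\rho,w,\tau$ and $Z$ as defined on $M_k$, and use $\bar g$ in the norms $[\,\cdot\,]_j$. Let $\cal X$ and $\cal Y$ be the Banach spaces of invariant symmetric 2-tensors with norms
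\[
\nm h_{\cal X}=\sup w^{-1}[h]_2,\qquad \nm f_{\cal Y}=\sup\rho^2w^{-1}[f]_0 .
\]

Given $\mu\in[\ha\ell,2\ell]$, we look for $h\in\cal X$ and $\beta,\nu\in\R$ such that $g=\bar g+h$ satisfies
\begin{equation}
\Ric(g)+\ha L_Yg-\mu g=\beta\tau,\qquad Y=\mu\bar X+\nu Z+W,\qquad W=-B_{\bar g}h .
\label{main}
\end{equation}
The field $W$ makes the equation elliptic, as in DeTurck's trick. We will not need $W$ or $\nu$ to vanish, since any solution with $\beta=0$ is a Ricci soliton.

Write $\bar\Delta_L$ for the Lichnerowicz Laplacian of $\bar g$. Equation \eqref{main} is
\begin{equation}
E_\mu+{\cal L}_\mu(h,\beta,\nu)+Q(h)+\ha\nu L_Zh=0,
\label{expand}
\end{equation}
where
\begin{align*}
E_\mu&=\Ric(\bar g)+\mu\bigl(\ha L_{\bar X}\bar g-\bar g\bigr),\\
{\cal L}_\mu(h,\beta,\nu)&=\ha\bar\Delta_Lh+\mu\bigl(\ha L_{\bar X}h-h\bigr)+\ha\nu L_Z\bar g-\beta\tau,\\
Q(h)&=\Ric(g)+\ha L_Wg-\Ric(\bar g)-\ha\bar\Delta_Lh .
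\end{align*}

\begin{lem}\label{errors}
We have $\nm{E_\mu}_{\cal Y}\lesssim\ell$ and $\nm{L_Zh}_{\cal Y}\lesssim\nm h_{\cal X}$. If $h,h'$ have norm at most $k^{-3/4}$ in $\cal X$, then $[Q(h)]_0\lesssim\rho^{-2}[h]_2^2$ and
\[
\nm{Q(h)-Q(h')}_{\cal Y}\lesssim k^{1/2}\bigl(\nm h_{\cal X}+\nm{h'}_{\cal X}\bigr)\nm{h-h'}_{\cal X}.
\]
\end{lem}

\begin{proof}
On $r\ge\frac15$ we have $E_\mu=\mu o$, and Lemma \ref{geom} applies. On $2m\le r\le\frac1{10}$ the metrics $g_k$ and $g_S$ are both Ricci-flat. So $\Ric(\bar g)$ consists of cross terms between $g_k-g_0$ and $g_S-g_0$, which are $O(m/r)$. The same bound holds on the rest of $r\le\frac15$, by \eqref{close}. The other term of $E_\mu$ is $O(\ell)$ on $r\le\frac15$. This proves the first estimate, and the second is immediate.

By \eqref{linric}, $Q$ has no constant or linear term. It is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and $\Rm*h*h$, with coefficients smooth in $h$. The remaining estimates follow, since $\sup w\le Ck^{1/2}$.
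\end{proof}

\section{Solving the equation mod $\tau$}
\label{s5}

We first patch together the three inverses from \S\ref{s2} and \S\ref{s3}. Each patching error is a negative power of $k$, which absorbs the logarithms.

\begin{prop}\label{inverse}
For large $k$ there are linear maps ${\cal P}_\mu:{\cal Y}\to{\cal X}\times\R^2$, norm-continuous in $\mu\in[\ha\ell,2\ell]$, with ${\cal L}_\mu{\cal P}_\mu={\rm id}$ and $\nm{{\cal P}_\mu}\lesssim1$.
\end{prop}

\begin{proof}
Let $\nm f_{\cal Y}\le1$. Split $f$ as
\[
f_1=\chi(k^{1/2}r)f,\qquad f_3=\bigl(1-\chi(k^{-1/4}R)\bigr)f,\qquad f_2=f-f_1-f_3 .
\]
Solve $\ha\Delta_Lh_1=f_1$ on the Schwarzschild manifold. On the support of $f_1$ we have $r^{-5/2}\le Ck^{-1/8}r^{-11/4}$. So Corollary \ref{schw}, with $\sigma=\ha$ and $\sigma=\frac34$, gives
\[
[h_1]_2\le C\min\bigl(r^{-1/2},\,k^{-1/8}r^{-3/4}\bigr).
\]
Let $(h_2,\beta)$ be given by Proposition \ref{ghinv} for $f_2$. Let $(h_3,\nu)$ be given by Proposition \ref{gauss} for $f_3$. Using both values of $\sigma$ there, we get $|\nu|\le C$ and
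\[
[h_3]_2\le C\min\bigl(w_1,\,k^{-1/8}w_{1/2}\bigr).
\]
Set $h=\zeta_1h_1+\zeta_2h_2+\zeta_3h_3$, where
\begin{gather*}
\zeta_1=\chi(k^{1/4}r),\qquad \zeta_2=\bigl(1-\chi(k^{3/4}r)\bigr)\chi(k^{-3/8}R),\qquad
\zeta_3=1-\chi(k^{-1/8}R).
\end{gather*}
Then $\zeta_jf_j=f_j$ and $\nm h_{\cal X}\lesssim1$. The difference ${\cal L}_\mu(h,\beta,\nu)-f$ has three kinds of terms.

First, there are terms involving derivatives of the $\zeta_j$. On the support of $\d\zeta_j$, the improved bounds above and in Proposition \ref{ghinv} give $[h_j]_2\lesssim k^{-1/16}w$. So these terms have norm $\lesssim k^{-1/16}$ in $\cal Y$.

Second, there are terms from the difference between $\bar g$ and the model metric. By \eqref{close} and Lemma \ref{geom}(iii), this difference is $O(k^{-1/4})$ on the support of each $\zeta_j$. So these terms have norm $\lesssim k^{-1/4}$.

Third, there are the drift terms $\mu(\ha L_{\bar X}-1)(\zeta_jh_j)$. For $j=1,2$ they have norm $\lesssim\ell$ in the inner and middle regions. In the outer region they have norm $\lesssim\sup\mu R^2\lesssim k^{-1/4}$, the supremum being over the support of $\zeta_2$. For $j=3$, the operator $\mu(\ha L_{z\cdot\pd}-1)=\ha\mu z\cdot\pd$ is already included in \eqref{ou}. The remainder is bounded by $C\mu R^{-4}[h_3]_2$, and has norm $\lesssim\ell$.

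Thus ${\cal L}_\mu(h,\beta,\nu)=f+K_\mu f$ with $\nm{K_\mu}\lesssim k^{-1/16}$. The map $f\mapsto(h,\beta,\nu)$ is norm-continuous in $\mu$, and so is $K_\mu$, by the description just given. Composing with $(1+K_\mu)^{-1}$ gives ${\cal P}_\mu$.
\end{proof}

\begin{thm}\label{solve}
For large $k$ and each $\mu\in[\ha\ell,2\ell]$, equation \eqref{main} has a smooth solution $(h,\beta,\nu)$, depending continuously on $\mu$, with
\[
\nm h_{\cal X}+|\beta|+|\nu|\lesssim\ell .
\]
On the middle region, $|\nabla^jh|\lesssim\ell\rho^{-j}$ for each $j\ge0$.
\end{thm}

\begin{proof}
Put $(h,\beta,\nu)={\cal P}_\mu f$. Then \eqref{expand} becomes
\[
f=-E_\mu-Q(h)-\ha\nu L_Zh .
\]
By Lemma \ref{errors}, the right hand side is a contraction of the ball of radius $\ell(\log k)^C$ in $\cal Y$, for a suitable $C$, uniformly in $\mu$. Its fixed point depends continuously on $\mu$.

Since $|h|\lesssim k^{-1/2}$, the tensor $g$ is a metric and \eqref{main} is a quasilinear elliptic system for $h$. Smoothness and the higher derivative bounds follow from Schauder estimates and Lemma \ref{geom}(i).
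\end{proof}

\section{Completing the proof of Theorem A}
\label{s6}

Let $(h,\beta,\nu)$ be as in Theorem \ref{solve}. We compute $\beta$ by pairing \eqref{expand} with $\zeta o$, where
\[
\zeta=\bigl(1-\chi(k^{1/2}r)\bigr)\chi(k^{-1/4}R).
\]
The support of $\zeta$ lies in both $M_k$ and $N_k$, and $Z$ vanishes on it. In this section inner products and integrals are those of $N_k$.

\begin{lem}\label{pairing}
We have
\begin{equation}
\Bigl|\beta\int\an{\tau,o}-4\pi(\mu-\ell)-\int\an{Q(h),\zeta o}\Bigr|\lesssim\ell^{5/4}.
\label{pair}
\end{equation}
Consequently $|\beta|\lesssim\ell^2$.
\end{lem}

\begin{proof}
By Lemma \ref{geom} and \eqref{close}, the term $\mu(\ha L_{\bar X}\bar g-\bar g)$ contributes $4\pi\mu+O(\ell^2)$.

Next consider $\Ric(\bar g)$, which is supported in $r\le\frac15$. Put $H=\bar g-g_k$. Then $\Ric(\bar g)=\Ric'_{g_k}(H)+O(m^2r^{-4})$, and the last term contributes $O(\ell^{3/2})$. The formal adjoint of $\Ric'_{g_k}$ annihilates $o$, since $\Delta_Lo=0$ and $\dv o=0$. So
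\[
\int\an{\Ric'_{g_k}(H),\zeta o}=\int\an{H,(\Ric'_{g_k})^*(\zeta o)}
\]
is an integral over the shell $k^{-1/2}\le r\le2k^{-1/2}$. With an error $O(\ell^{3/2})$, we may there replace $g_k$ by $g_0$, $H$ by $2mS/r$ from \eqref{tail}, and $o$ by its value $o_0$ at $r=0$.

As distributions on $\R^3$, we have $B_{g_0}(S/r)=0$ and $\Ric'_{g_0}(2mS/r)=4\pi mS\,\delta_0$, where $\delta_0$ is the Dirac mass. We test this against the tensor $(\zeta-1)o_0$, restricted to the inner region, where it has compact support. The normalized measure of $g_0$ is $\sqrt2\,\d x$. Also $\an{S,o_0}=2$, because $\tr o_0=0$ and $o_0(\pd_t,\pd_t)=-1$. Hence
\[
\int\an{\Ric(\bar g),\zeta o}=-8\sqrt2\,\pi m+O(\ell^{3/2})=-4\pi\ell+O(\ell^{3/2}).
\]

Now we use $[h]_2\lesssim\ell w$. Replacing $\bar\Delta_Lh$ by $\Delta_Lh$ for $g_k$ costs
\[
\lesssim\int_{k^{-1/2}}^1(\ell/r)\,\ell r^{-5/2}\,r^2\d r\lesssim\ell^{7/4}.
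\]
After integrating by parts, only terms with derivatives of $\zeta$ remain. They are $\lesssim\ell^{5/4}$ at the inner cutoff and $\lesssim\ell^{7/4}$ at the outer one. The drift term $\mu(\ha L_{\bar X}h-h)$ contributes $\lesssim\ell^2$; in the middle region its integrand is $\lesssim\ell^2\rho^{-2}$. This proves \eqref{pair}.

Since $|Q(h)|\lesssim\ell^2w^2\rho^{-2}$, the integral of $|\an{Q(h),\zeta o}|$ is $\lesssim\ell^2$ over $d\ge\frac18$. Over $d\le\frac18$ it is $\lesssim\ell^2\int\rho^{-3}\lesssim\ell$. Lemma \ref{geom}(iv) now gives $|\beta|\lesssim\ell^2$.
\end{proof}

This bound on the quadratic term is no smaller than the main term $4\pi(\mu-\ell)$. To improve it, we use the fact that the large part of $o$ is a Lie derivative. The Einstein--Hilbert action is invariant under diffeomorphisms, and the resulting Bianchi identity removes that part.

\begin{lem}\label{quadratic}
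$\bigl|\int\an{Q(h),\zeta o}\bigr|\lesssim\ell^2$.
\end{lem}

\begin{proof}
We work in the tube $d\le\frac13$, where $\bar g=g_k$. Write $B=B_{g_k}$ and $Q=Q(h)$, and put
\[
{\cal R}=\Ric(g)+\ha L_Wg=\ha\Delta_Lh+Q .
\]
Equation \eqref{main} says that ${\cal R}=\beta\tau-\mu o-\mu(\ha L_Xh-h)$. We have $|\beta|\lesssim\ell^2$ and $Bo=0$. Together with Theorem \ref{solve}, this gives
\[
[{\cal R}]_1\lesssim\ell\rho^{-1},\qquad [B{\cal R}]_0+[BQ]_0\lesssim\ell^2\rho^{-3}.
\]
By \eqref{commute}, $\nabla^*\nabla W=2BQ-2B{\cal R}$. As $\rho\ge\ell$, we get $[\nabla^*\nabla W]_0\lesssim\ell\rho^{-2}$. On the boundary of the tube, $|W|\lesssim\ell$. Kato's inequality and the maximum principle, with the barrier $U$ of \eqref{newton}, show that $|W|\lesssim\ell$ throughout the tube. So $[W]_2\lesssim\ell$ on $d\le\frac14$.

The Bianchi identity gives $B_g{\cal R}=\ha B_gL_Wg$. Also $B\Delta_Lh=BL_Wg_k$, by \eqref{commute}. Therefore
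\[
BQ=(B-B_g){\cal R}+\ha\bigl(B_gL_Wg-BL_Wg_k\bigr).
\]
Since $[h]_2\lesssim\ell$, the bounds on $\cal R$ and $W$ give $|BQ|\lesssim\ell^2\rho^{-2}$ on $d\le\frac14$.

Let $X'=\chi(8d)X$. Then $|X'|+|\dv X'|\lesssim1$, because $\dv X=4$. Hence
\[
\Bigl|\int\an{Q,\ha L_{X'}g_k}\Bigr|=\Bigl|\int\bigl(\an{BQ,X'}-\ha\tr Q\,\dv X'\bigr)\Bigr|\lesssim\ell^2 .
\]
The tensor $o-\ha L_{X'}g_k$ is $\lesssim1$ on the middle region, and there $\int|Q|\lesssim\ell^2$. The other regions were dealt with in Lemma \ref{pairing}.
\end{proof}

\begin{proof}[Proof of Theorem A and Corollary B]
By Lemmas \ref{pairing} and \ref{quadratic},
\begin{equation}
\Bigl|\beta(\mu)\int\an{\tau,o}-4\pi(\mu-\ell)\Bigr|\lesssim\ell^{5/4}.
\label{reduced}
\end{equation}
So for large $k$ the continuous function $\beta$ is negative at $\mu=\ha\ell$ and positive at $\mu=2\ell$. Choose $\mu$ with $\beta(\mu)=0$. Then $g$ satisfies
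\[
\Ric(g)+\ha L_Yg=\mu g,\qquad \mu>0 .
\]

The metric $g$ is uniformly equivalent to $\bar g$, so it is complete. On the end its curvature is bounded by a multiple of $R^{-2}$. The field $Y$ grows at most linearly, so it is complete. By Theorem \ref{known}(a),(b), $(M_k,g)$ is an asymptotically conical shrinker.

For fixed $k$, equation \eqref{expand} bounds $|z\cdot\pd h|$ by a multiple of $R^{-2}$, so $h$ has a limit along each ray. The cone is therefore $(\R^4\setminus\{0\})/\Z_k$, with a metric for which the dilations are homotheties. Its link meets each ray once, transversely, and so is diffeomorphic to $S^3/\Z_k$.

We saw in \S\ref{s4} that $M_k$ is simply-connected with $b_2=k+1$. In particular $g$ is not flat. If $g$ were Einstein, it would be Ricci-flat by curvature decay. Then $\nabla^2f=\mu g$, which forces $M_k\cong\R^4$. A noncompact, simply-connected Riemannian product whose curvature tends to zero is flat, so $g$ is not a product. Theorem \ref{known}(c) shows that $g$ is not K\"ahler for either orientation. This proves Theorem A, and Corollary B follows from Theorem \ref{known}(d).
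\end{proof}

\section{Conclusions}
\label{s7}

Equation \eqref{reduced} shows that $k\mu\to1$. Its leading term can be read in the manner of \cite{JLS}. Fix $\mu$ and let the radius $a$ of the polygon vary. The central circle then has squared length $8\pi^2\ell^2a$, and $o$ has squared $L^2$ norm $8\pi^2\ell a^2$ for the unnormalized measure. The balancing condition becomes $\mu a=\ell$, which says that $a$ is the critical point of
\[
a\longmapsto 4\pi^2\ell\mu a^2-8\pi^2\ell^2a .
\]
The second term is the contribution of the Schwarzschild piece. Without it there would be no critical point with $a>0$.

Our argument gives no explicit lower bound for $k$, and it produces only noncompact shrinkers. We have not studied their stability. We expect them to be unstable under Ricci flow, as the Riemannian Schwarzschild metric is. This leaves the following problems.

\begin{quest}
What is the least $k$ for which $M_k$ carries a shrinker? Is there a compact $4$-dimensional shrinker whose universal cover is neither Einstein nor K\"ahler? Are there only finitely many simply-connected, linearly stable shrinkers in dimension four?
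\end{quest}

\end{document}
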